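\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hL}{\widehat{\Lambda}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Finiteness of the metric measure curvature of non-collapsed RCD spaces and its applications}
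\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a non-collapsed $\mathrm{RCD}(K,n)$ space without boundary, we prove that the volume of balls of radius $r$ is Euclidean up to a relative error of order $r^2$ in $L^1$. The constant depends only on $K$, $n$ and a lower volume bound. These spaces therefore have locally finite mm-curvature, which answers a question raised by Kapovitch--Lytchak--Petrunin for Alexandrov spaces. As an application, the points of density at most $1-\eps$ have $(n-2)$-dimensional measure $O(1/\eps)$.
\end{abstract}
\tableofcontents

\section{Introduction}

The work of Sturm \cite{St06} and Lott--Villani \cite{LV09} gave a meaning to lower Ricci curvature bounds on metric measure spaces. Requiring in addition a linear heat flow leads to $\mathrm{RCD}(K,N)$ spaces \cite{AGS14,G15}. We work with the non-collapsed $\mathrm{RCD}(K,n)$ spaces $(X,\dist,\mathscr{H}^n)$ of De Philippis--Gigli \cite{DG18}. They include non-collapsed Ricci limit spaces and $n$-dimensional Alexandrov spaces. Such a space has \emph{no boundary} in an open set if no tangent cone at a point of that set is a half-space. Put
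\[
\V(x,r):=\frac{\mathscr{H}^n(B_r(x))}{\omega_nr^n},\qquad \Theta(x):=\lim_{r\downarrow0}\V(x,r)\in(0,1].
\]

On a smooth manifold,
\begin{equation}\label{smooth}
1-\V(x,r)=\frac{\mathrm{Scal}(x)}{6(n+2)}\,r^2+o(r^2).
\end{equation}
Kapovitch--Lytchak--Petrunin \cite{KLP21} studied the measures $(1-\V(\cdot,r))\mathscr{H}^n$ on singular spaces. They say that the \emph{mm-boundary vanishes} if these measures are $o(r)$, and that the \emph{mm-curvature is locally finite} if they are locally $O(r^2)$. They proved the second property for Alexandrov surfaces without boundary and asked about higher dimensions.

The first order is understood. Bru\`e--Mondino--Semola \cite{BMS23} proved that the mm-boundary vanishes on non-collapsed RCD spaces without boundary. Huang \cite{Hu26} recently combined their expansion with an integral type Gauss--Green formula to read off the mean curvature of level sets from volumes of small balls. The second order is where curvature appears, and where singularities of codimension two contribute. Our main result treats this order.

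\begin{thm}[Second order volume estimate]\label{main}
Let $(X,\dist,\mathscr{H}^n)$ be a non-collapsed $\mathrm{RCD}(K,n)$ space, $n\geqslant2$, with no boundary in $B_2(x_0)$ and with $\mathscr{H}^n(B_1(x_0))\geqslant v>0$. There is $C=C(K,n,v)$ such that, for all $r\in(0,1]$,
\begin{equation}\label{main1}
\int_{B_1(x_0)}|1-\V(x,r)|\dd\mathscr{H}^n(x)\leqslant Cr^2 .
\end{equation}
More precisely, every $r$-separated set $\{x_i\}\subset B_1(x_0)$ satisfies
\begin{equation}\label{main2}
\sum_i|1-\V(x_i,r)|\leqslant Cr^{2-n}.
\end{equation}
\end{thm}

\begin{cor}[Finiteness of the mm-curvature]\label{mm}
Non-collapsed $\mathrm{RCD}(K,n)$ spaces without boundary, and in particular Alexandrov spaces without boundary, have locally finite mm-curvature.
\end{cor}

A further application concerns the singular set.

\begin{thm}[Size of the singular set]\label{sing}
Under the assumptions of Theorem \ref{main}, let $S_\eps:=\{\Theta\leqslant1-\eps\}\cap B_1(x_0)$. Then
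\[
\int_{B_1(x_0)}(1-\Theta)\dd\mathscr{H}^{n-2}\leqslant C,\qquad
\mathscr{H}^n(B_r(S_\eps))\leqslant\frac{Cr^2}{\eps},\quad\forall \eps,r\in(0,1).
\]
In particular $\mathscr{H}^{n-2}(S_\eps)\leqslant C/\eps$.
\end{thm}

Bounds with an unspecified dependence on $\eps$ are due to Cheeger--Jiang--Naber \cite{CJN21} for Ricci limit spaces and to Li--Naber \cite{LN20} for Alexandrov spaces. For RCD spaces, \cite{ABS19} gives Minkowski bounds with a loss in the exponent of $r$. The rate $1/\eps$ and its summable form are predicted in \cite[Section 2.3]{N20}; see also \cite{LN20}. Here we measure the strength of a singularity by its density.

\begin{remark}
For smooth manifolds, letting $r\to0$ in (\ref{main1}) gives the $L^1$ bound on scalar curvature of \cite[Conjecture 2.18]{N20}. Earlier results are Petrunin's bound under a lower sectional curvature bound \cite{P09}, the $L^p$ bound for $p<1$ of Jiang--Naber \cite{JN21}, and the K\"ahler case of Jiang--Liu \cite{JL26}. Bounds of this kind concern only the limit $r\to0$ on smooth spaces. Theorem \ref{main} is uniform in $r$ and applies to spaces with no smooth approximation. To our knowledge Corollary \ref{mm} was open for Alexandrov spaces of dimension $n\geqslant3$, although \cite{P09} has long been available.
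\end{remark}

\begin{remark}
The order $r^2$ is optimal by (\ref{smooth}), and a boundary produces a term of order $r$. The dependence on $v$ is necessary even in the limit $r\to0$, by the examples of Xu \cite{X26}.
\end{remark}

\subsection{Organization of the paper}
Section \ref{sec2} fixes notation and introduces the energy of a ball, namely the least mass of the Bochner measure among harmonic charts on it. Section \ref{sec3} studies blow-ups of this measure and bounds $1-\V$ linearly by the energy. The task is then to sum energies over disjoint balls.

Section \ref{sec4} does this for balls on which $n-2$ given harmonic functions are non-degenerate. The tool is a weak Gauss--Bonnet formula on their level sets, in the spirit of Stern \cite{St22} and of the slicing argument of Cheeger--Naber \cite{CN15}. It uses only Hessians of harmonic functions.

Section \ref{sec5} shows that, on an almost Euclidean ball, degeneration affects only a small part of the energy. Section \ref{sec6} removes the almost Euclidean assumption by induction on the volume ratio. Both sections use sharp cone splitting, transformations and necks, which are ideas from \cite{JN21,CJN21}. They also average a monotone quantity against a measure, as in Naber--Valtorta \cite{NV17}. We do not assume that the neck theorems of \cite{CJN21} extend to RCD spaces.

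\section{Preliminaries}\label{sec2}
We use the following conventions.
\begin{itemize}
\item $(X,\dist,\m)$, with $\m=\mathscr{H}^n$, is a non-collapsed $\mathrm{RCD}(-\kappa,n)$ space, $\kappa>0$ and $n\geqslant3$. Rescaling a ball of radius $r$ to unit size replaces $\kappa$ by $\kappa r^2$.
\item For a ball $B$, $r_B$ is its radius and $aB$ is the concentric ball of radius $ar_B$. We estimate only on balls with $\kappa r_B^2$ bounded and volume ratio bounded below.
\item $A\lesssim A'$ means $A\leqslant CA'$. Constants $C,c>0$ depend on $n$ and on the lower volume bound. On almost Euclidean balls they depend only on $n$.
\item $\Psi$ denotes any quantity tending to $0$ with a small parameter $\eps$. Statements about $\eps$-regular balls and $\eps$-charts, defined below, are asserted for sufficiently small $\eps$.
\item A finite family of balls $B$ is \emph{separated} if the balls $10B$ are disjoint. It \emph{lies in} a set if all the balls $10B$ are contained in that set.
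\end{itemize}

\subsection{Convergence of RCD spaces}
Besides the Bishop--Gromov, Poincar\'e, Sobolev and weak Harnack inequalities, we use the following facts.
\begin{enumerate}
\item[(F1)] Pointed sequences with a lower volume bound subconverge to non-collapsed spaces, and $\mathscr{H}^n$ converges. One has $\V(x,r)\leqslant1+C\kappa r^2$ \cite{DG18}. An $\mathrm{RCD}(0,n)$ space with $\V(x,\cdot)$ constant is a metric cone with vertex $x$ \cite{DG16}, and it is $\R^n$ if the constant is $1$. The vertices of a cone form the factor $\R^m\times\{o\}$ of a splitting $\R^m\times C(Y)$.
\item[(F2)] A non-collapsed limit of spaces with no boundary in $B_2(x_k)$ has no boundary in $B_1(\lim x_k)$ \cite{BNS22}.
\item[(F3)] If $f$ is harmonic on $B$ and $a<1$ is fixed, then $\sup_{aB}|\nabla f|\lesssim r_B^{-1}\fint_B|f|$ \cite{J14}. Along converging spaces, bounded harmonic functions subconverge locally uniformly and strongly in $H^{1,2}_{\rm loc}$. On smaller balls, every harmonic function on the limit arises in this way \cite{AH18}.
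\item[(F4)] If a ball in an $\mathrm{RCD}(0,n)$ space carries $m$ harmonic functions with orthonormal gradients, then on a smaller ball of definite size they split off a factor $\R^m$ \cite{BNS22}.
\end{enumerate}

\subsection{Calculus in RCD spaces}
For functions that are locally test functions, let $\boldsymbol\Gamma_2$ be the measure valued operator of \cite{S14}. The \emph{Bochner measure} is
\[
\Lambda(f,g):=\boldsymbol\Gamma_2(f,g)+\kappa\langle\nabla f,\nabla g\rangle\m=\langle\Hess f,\Hess g\rangle\m+\mathcal{R}(f,g).
\]
Here $\mathcal{R}$ is symmetric and bilinear, and $\mathcal{R}(f,f)\geqslant0$ \cite{G18}. Moreover $\tr\Hess f=\Delta f$ \cite{Han18}. We write $\Lambda^f:=\Lambda(f,f)$, summed over the components if $f$ is a map. Thus $\Lambda^{f+g}\leqslant2\Lambda^f+2\Lambda^g$. For harmonic functions,
\[
2\Lambda(f,g)=\boldsymbol\Delta\langle\nabla f,\nabla g\rangle+2\kappa\langle\nabla f,\nabla g\rangle\m .
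\]
The Gram matrix of a map $f$ is $G^f:=(\langle\nabla f^a,\nabla f^b\rangle)$, and $G^f_B$ is its average over $B$.

\begin{lem}\label{basic}
Let $B=B_r(x)$, $B_j:=2^{-j}B$ and $a_j:=r_{B_j}^{2-n}\Lambda^f(B_j)$.
\begin{enumerate}
\item[$(1)$] For fixed $a<1$, $\Lambda^f(aB)\lesssim\int_B\big((\Delta f)^2+r^{-2}|\nabla f|^2\big)\dd\m$.
\item[$(2)$] If $f$ is harmonic, then $\sum_{j\geqslant1}a_j\lesssim\fint_B|\nabla f|^2$.
\item[$(3)$] If $f$ is harmonic and $|\nabla f|\lesssim1$, then
\[
\fint_{B_i}|G^f-G^f_B|\lesssim\fint_B|G^f-G^f_B|+\kappa r^2+\sum_{j<i}a_j .
\]
\end{enumerate}
\end{lem}
\begin{proof}
For (1), integrate the square of a cut-off function against $\boldsymbol\Gamma_2(f,f)$ and absorb the Hessian.

For (2), let $S_j:=\sup_{B_j}|\nabla f|^2$. For $j\geqslant3$, the weak Harnack inequality for $S_{j-2}-|\nabla f|^2$ gives
\[
a_j\lesssim\fint_{B_{j-1}}(S_{j-2}-|\nabla f|^2)+\kappa r_{B_j}^2S_1\lesssim S_{j-2}-S_j+\kappa r_{B_j}^2S_1 .
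\]
Sum over $j$, and use (1) and (F3).

For (3), let $O_j:=\fint_{B_j}|G^f-G^f_{B_j}|$. On $B_j$, the matrix $G^f$ differs from its harmonic replacement by $C(a_j+\kappa r_{B_j}^2)$ in mean. By (F3) there is a fixed $l$ with $O_{j+l}\leqslant O_j/2+C(a_j+\kappa r_{B_j}^2)$. Sum this inequality and use $|G^f_{B_{j+1}}-G^f_{B_j}|\lesssim O_j$.
\end{proof}

\subsection{Harmonic charts}
\begin{defn}
Let $u:B\to\R^n$ be harmonic, with $G=G^u$ and $G_B$ invertible. Put
\[
\theta(u,B):=r_B^{2-n}\sum_{a,b}(G_B^{-1})_{ab}\,\Lambda(u^a,u^b)(B)+\kappa r_B^2,
\]
\[
\vartheta(B):=\min\{1,\inf_u\theta(u,B)\},\qquad e(B):=\vartheta(B)\,r_B^{n-2}.
\]
We call $e(B)$ the \emph{energy} of $B$. A ball $B_r(x)$ is \emph{$\eps$-regular} if $\kappa r^2\leqslant\eps^4$ and $\V(x,r/\eps)\geqslant1-\eps$. If in addition $\theta(u,B)\leqslant\eps$, then $u$ is an \emph{$\eps$-chart}.
\end{defn}

The number $\theta$ is unchanged by affine transformations of $u$. A chart is \emph{normalized} if $G_B=I$ and it maps the center to $0$. We always normalize by the Gram--Schmidt process, which preserves the span of the first $n-2$ components.

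For normalized $u$, the Poincar\'e inequality gives $\fint_B|G-I|\lesssim\theta(u,B)^{1/2}$. Hence $\vartheta(B')\lesssim\vartheta(B)$ whenever $B'\subset B$ have comparable radii. Balls inside an $\eps$-regular ball are $\Psi$-regular, and they satisfy $\vartheta\leqslant\Psi$ by (F1) and (F3).

\begin{prop}[Transformation and Reifenberg theorems \cite{CJN21,BNS22,HP23}]\label{transf}
Let $u$ be a normalized $\eps$-chart on $B_1=B_1(x)$. Then $\theta(u,B')\leqslant\Psi$ for every ball $B'\subset B_{3/4}$. On $B_{3/4}$, $u$ is a $\Psi$-isometry and a homeomorphism onto an open set. Its inverse is $(1-\Psi)$-H\"older with bounded constant.
\end{prop}

Fix $L$, and let $B',B''\subset B_{1/2}$ with $B'\subset LB''$. The proposition and (F3) give
\begin{equation}\label{compare}
G_{B'}\lesssim G_{B''},\qquad\text{and}\qquad G_{B'}\leqslant(1+\Psi)G_{B''}\ \text{ if also }B''\subset LB'.
\end{equation}
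For a normalized chart we write $H:=G-I$ and $J:=\sqrt{\det G}$. We let $\sigma$ be the least eigenvalue of $G$, and $\Lambda$ the matrix $(\Lambda(u^a,u^b))$. The Sobolev inequality gives
\begin{equation}\label{sob}
\|\nabla H\|_{L^2(B_{3/4})}+\|H\|_{L^{2n/(n-2)}(B_{3/4})}\lesssim\theta(u,B_1)^{1/2}.
\end{equation}

\begin{lem}\label{chart}
Fix $p<2$ and $q<\infty$. Let $u$ be a normalized $\eps$-chart on $B_1$, and let $g$ be harmonic on $B_1$.
\begin{enumerate}
\item[$(1)$] $\|\sigma^{-1}\|_{L^q(B_{1/2})}\lesssim1$.
\item[$(2)$] There is $\ell\in\R^n$, with $|\ell|\lesssim\|\nabla g\|_{L^2}$, such that $g':=g-\ell\cdot u$ satisfies $\|\nabla g'\|_{L^2(B_{1/2})}\lesssim\|\Hess g'\|_{L^2(B_{1/2})}$.
\item[$(3)$] If $dg=\sum_a\ell_a(x)\,du^a$, then $\|\ell\|_{L^\infty(B_{1/4})}\lesssim\|\nabla g\|_{L^2}$.
\item[$(4)$] In the coordinates $z=u$ on $B_{1/2}$ one has $\m=J^{-1}\mathrm{d}z$. Functions in $H^{1,2}$ belong to $W^{1,p}$, Lipschitz functions belong to $W^{1,q}$, and $df=\sum\partial_af\,du^a$. With summation over repeated indices,
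\begin{equation}\label{pde}
\partial_b\Big(\frac{G^{ab}}{J}\Big)=0,\qquad
\Delta_zH=2\Lambda-2\kappa G\m+\partial_c\partial_d\Big(H\Big(\delta^{cd}-\frac{G^{cd}}J\Big)\Big).
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\mathcal{M}$ be the maximal function of $|\Hess u|^2$. By (\ref{compare}), $|G_{B_s(y)}^{-1}|\lesssim s^{-\Psi}$. By the Poincar\'e inequality, the relative change of $G_{B_s(y)}$ from $s$ to $s/2$ is at most $Cs^{1-\Psi}\mathcal{M}(y)^{1/2}$. These changes have bounded sum over dyadic $s\leqslant(2+\mathcal{M}(y))^{-1}$. Therefore
\begin{equation}\label{sigma}
\sigma^{-1}\lesssim(2+\mathcal{M})^{\Psi}\quad\m\text{-a.e.},
\end{equation}
and the weak type estimate for $\mathcal M$ proves (1).

(2) All norms here are taken on $B_{1/2}$. Choose $\ell$ so that each $\langle\nabla g',\nabla u^a\rangle$ has mean zero. We have $|\nabla g'|\lesssim|\langle\nabla g',\nabla u\rangle|+|H||\nabla g'|$. The Poincar\'e inequality therefore gives $\|\nabla g'\|_1\lesssim\|\Hess g'\|_2+\Psi\|\nabla g'\|_2$. Applied to $|\nabla g'|$, it gives $\|\nabla g'\|_2\lesssim\|\nabla g'\|_1+\|\Hess g'\|_2$. Combine the two inequalities.

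(3) Scale $g$ so that $\|\nabla g\|_{L^2}$ is a small dimensional constant. Adding $tg$ to $u^a$, with $|t|\leqslant1$, gives a chart on $B_{1/2}$. For these charts, (\ref{sigma}) bounds $\sigma$ from below at almost every point, uniformly in rational $t$, and hence for all $t$. So $1+t\ell_a(x)\neq0$ for all $|t|\leqslant1$, that is, $|\ell_a(x)|<1$.

(4) The formula for $\m$ is the area formula. Let $\xi_a:=(G^{-1})_{ab}\nabla u^b$. The field $J\xi_a$ is bounded. By (1) and the chain rule, its coefficients $JG^{-1}$ are Sobolev functions. Substitute
\[
dG^{ab}=\Hess u^a(\nabla u^b,\cdot)+\Hess u^b(\nabla u^a,\cdot),\qquad\tr\Hess u^a=0 .
\]
This gives $\dv(J\xi_a)=0$, so $\langle\nabla f,\xi_a\rangle$ is the distributional derivative $\partial_af$. Its integrability follows from (1). Finally, test $\Delta u^a=0$ and $\boldsymbol\Delta H=2\Lambda-2\kappa G\m$ with $\phi(u)$, and use $\Delta(\phi(u))=G^{cd}(\partial_c\partial_d\phi)(u)$. This is (\ref{pde}).
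\end{proof}

\begin{lem}[Gluing]\label{glue}
Fix $L\geqslant1$. If $B$ is $\eps$-regular, then
\[
\vartheta(B)\leqslant C(n,L)\sup_{y\in4B}\vartheta(B_{r_B/L}(y)).
\]
\end{lem}
\begin{proof}
Let $r_B=1$, and call the supremum $\delta^2$. We may assume $\delta$ is small. Put $s:=1/(100L)$. For each $y$ in a maximal $s$-separated subset of $4B$, choose a normalized $u_y$ on $B_{1/L}(y)$ with $\theta\leqslant2\delta^2$.

If $\dist(y,y')\leqslant10s$, Lemma \ref{chart}(2) and (F3) give $u_{y'}=A_{y'y}u_y+O(\delta)$ in the Lipschitz norm on $B_{20s}(y)$, with $A_{y'y}$ affine. Both Gram matrices are $I+O(\delta)$ in mean, so we may take $A_{y'y}$ to be an isometry. The ball $4B$ is almost Euclidean. Hence a loop of bounded length in the net, with steps at most $5s$, can be filled by boundedly many triangles with sides at most $10s$. After composing the $u_y$ with isometries along a spanning tree, we thus have $u_{y'}-u_y=O(\delta)$ whenever $\dist(y,y')\leqslant5s$.

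Let $\{\varphi_y\}$ be a Lipschitz partition of unity subordinate to $\{B_{2s}(y)\}$, and let $f:=\sum\varphi_yu_y$. Then $|\nabla(f-u_y)|\lesssim\delta$ on $B_{3s}(y)\cap3B$. For $\psi\in H^{1,2}_0(3B)$,
\[
\int\langle\nabla f,\nabla\psi\rangle=\sum_y\int\langle\nabla(f-u_y),\nabla(\varphi_y\psi)\rangle=O(\delta)\|\nabla\psi\|_{L^2}.
\]
So the harmonic replacement $U$ of $f$ on $3B$ satisfies $\|\nabla(U-f)\|_{L^2}\lesssim\delta$. Lemma \ref{basic}(1), applied to $U-u_y$, gives $\theta(U,B)\lesssim\delta^2$.
\end{proof}

\subsection{Entropy and cone splitting}
We use Ni's entropy formula \cite{Ni04}, the parabolic counterpart of the monotonicity formulas in \cite{C12,Hu26}. Let $\mathsf{p}=\mathsf{p}_t(x,\cdot)$ be the heat kernel, and let $f_{x,t}=f:=-\log\mathsf{p}$. Set
\[
\Lambda_{x,t}:=\Big|\Hess f-\frac{\mathrm g}{2t}\Big|^2\m+\mathcal{R}(f,f),\qquad
\mathcal{N}(t):=\int f\mathsf{p}\dd\m-\frac n2\log(4\pi et),
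\]
where $\mathrm g$ is the Riemannian metric of $X$. The chain rule and $\tr\Hess=\Delta$ give
\[
(\partial_t-\boldsymbol\Delta)\Big(t^2\mathsf{p}\Big(\frac n{2t}-\Delta f\Big)\Big)=2t^2\mathsf{p}\,\big(\Lambda_{x,t}-\kappa|\nabla f|^2\m\big).
\]
The Gaussian estimates of \cite{JLZ16} allow us to integrate this identity against cut-off functions tending to $1$. We obtain
\begin{equation}\label{ni}
2t\int\mathsf{p}\dd\Lambda_{x,t}=-(t\mathcal{N})''+O(\kappa).
\end{equation}
Let $\D(x,r)$ be the integral of the left hand side over $t\in[r^2,2r^2]$.

\begin{lem}\label{drop}
Consider a sequence of spaces with $\kappa_k\to0$, and numbers $s_k\leqslant1$ and $L_k\to\infty$. Suppose $\V(x_k,t)\to V>0$ uniformly for $t\in[s_k/L_k,L_k]$. Then $\sum_{s_k\leqslant2^{-j}\leqslant1}\D(x_k,2^{-j})\to0$.
\end{lem}
\begin{proof}
By (\ref{ni}), the sum is at most $(t\mathcal N)'(s_k^2)-(t\mathcal N)'(2)+o(1)$. At the scales $s_k$ and $1$ the spaces subconverge to cones of volume ratio $V$. At the vertex of such a cone, $\mathsf p=V^{-1}(4\pi t)^{-n/2}e^{-\dist^2/4t}$, so $\mathcal N\equiv\log V$. Heat kernels converge \cite{AHT18}, and $t\mathcal N$ is concave up to $O(\kappa t^2)$. Hence both derivatives tend to $\log V$.
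\end{proof}

The next lemma is a form of the sharp cone splitting of \cite{CJN21}. Call a measure on $\R^m$ \emph{spread} if it is not concentrated on an affine subspace of dimension at most $n-3$. In particular, a spread measure is non-zero.

\begin{lem}\label{split}
Let $(X_k,x_k)$ converge to a cone, with $\kappa_k\to0$. Suppose that measures $\nu_k$ on $B_5(x_k)$ converge to a finite spread measure on the set of vertices. Along a subsequence there are harmonic maps $\Phi_k:B_{20}(x_k)\to\R^{n-2}$, converging to $n-2$ orthonormal linear functions of the Euclidean factor, such that
\[
\Lambda^{\Phi_k}(B_{20}(x_k))\leqslant C\int\D(y,1)\dd\nu_k(y)
\]
with $C$ independent of $k$.
\end{lem}
\begin{proof}
Take small fixed neighborhoods of $n-1$ affinely independent points in the support of the limit measure. By Chebyshev's inequality they contain points $y_0,\dots,y_{n-2}\in X_k$ that converge to affinely independent vertices and satisfy $\D(y_a,1)\leqslant CD_k$. Here $D_k:=\int\D(y,1)\dd\nu_k$. The Gaussian lower bound provides $t_a\in[1,2]$ with $\Lambda_{y_a,t_a}(B_{40}(x_k))\leqslant CD_k$.

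Let $g_a:=4t_af_{y_a,t_a}-4t_0f_{y_0,t_0}$. The multiples of $\mathrm g$ cancel in the Hessian, so $\Lambda^{g_a}(B_{40})\leqslant CD_k$. In particular $\|\Delta g_a\|_{L^2(B_{40})}^2\leqslant CD_k$. Up to constants, the $g_a$ converge to differences of squared distances from vertices. These are independent linear functions. Replace each $g_a$ by the harmonic function on $B_{40}$ with the same boundary values. By the Poincar\'e inequality and Lemma \ref{basic}(1), the bound on the Bochner measure persists on $B_{20}$. The limit is unchanged, since $\D(y_a,1)\to0$ by Lemma \ref{drop}. Finally, orthonormalize.
\end{proof}

\section{Blow-up of the Bochner measure and volume of balls}\label{sec3}
The goal of this section is to compare $1-\V$ with $\vartheta$, and to describe the balls on which $\theta$ fails to decay. Both rest on a Bianchi identity for blow-ups.

\subsection{The linearized Bianchi identity}
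Let $u_k$ be normalized $\eps_k$-charts on unit balls, with $\eps_k\to0$, and let $\theta_k:=\theta(u_k,B_1)$. We work in the coordinates $z$. By (\ref{sob}) and Lemma \ref{chart}, along a subsequence and on $B_{1/3}(0)$,
\[
H_k/\sqrt{\theta_k}\to h,\qquad\Lambda_k/\theta_k\rightharpoonup\hL\geqslant0 .
\]
The first convergence is weak in $W^{1,p}$ for $p<2$, and strong in $L^q$ for $q<2n/(n-2)$. We call $(h,\hL)$ a \emph{blow-up}.

\begin{lem}\label{blow}
Every blow-up has the following properties.
\begin{enumerate}
\item[$(1)$] $\Delta h=0$ and $\partial_bh^{ab}=\frac12\partial_a\tr h$. The matrix measure $T:=\frac12(\tr\hL)I-\hL$ satisfies $|\dv T|\lesssim1$ on $B_{1/4}(0)$.
\item[$(2)$] $\tr\hL(B_s(z))\lesssim s^{n-2}$ for $|z|,s\leqslant1/8$.
\item[$(3)$] Suppose $\hL^{aa}\leqslant C_1\,\mathrm{d}z$ on $B_{10^{-5}}(0)$ for all $a<n$. Then $\tr\hL(B_s(0))\leqslant C(n,C_1)\,s^{n-1}$.
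\end{enumerate}
\end{lem}
\begin{proof}
(1) Write $\mathsf B(S)^a:=\partial_bS^{ab}-\frac12\partial_a\tr S$. We have
\[
G/J=I+H-\tfrac12(\tr H)I+Q(H)+O(|H|^3\sigma^{-C})
\]
with $Q$ quadratic. Since $H$ is bounded, the remainder is $o(\theta_k)$ in $L^1$. Dividing (\ref{pde}) by $\sqrt{\theta_k}$ gives the equations for $h$. In particular each derivative of $h$ is bounded on $B_{1/4}(0)$ by a dimensional constant.

Now apply $\mathsf B$ to the second equation of (\ref{pde}). By the first equation, $\mathsf B(H)=-\dv Q(H)+o(\theta_k)$ as distributions. So all terms linear in $H$ disappear. After division by $\theta_k$, we find that $\mathsf B(\hL)=-\dv T$ is a sum of third derivatives of quadratic expressions in $h$.

(2) Put the origin at the center of the ball. Let $\chi$ be non-increasing, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$, and let $\chi_s:=\chi(|z|/s)$. Testing $\dv T$ with $\chi_sz$ gives
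\[
\frac{\mathrm d}{\mathrm ds}\Big(s^{2-n}\int\chi_s\dd\tr\hL\Big)=-2s^{-n}\int|z|\,\chi'\Big(\frac{|z|}s\Big)\dd\hL\Big(\frac z{|z|},\frac z{|z|}\Big)+O(s^2)\geqslant-Cs^2 .
\]

(3) Let $S:=\mathrm{diag}(1,\dots,1,-1)$ and $a(s):=s^{-n}\int\chi_s\dd\hL^{nn}$. Write $T=\frac12\hL^{nn}S+T'$. Positivity of $\hL$ and the Cauchy--Schwarz inequality give $|T'|(B_s)\leqslant Cs^n(1+a(2s)^{1/2})$. Test $\dv T$ with $\chi_sSz$. Since $\langle S,\nabla(\chi_sSz)\rangle=\dv(\chi_sz)$, we obtain $|sa'(s)|\leqslant C(1+a(2s)^{1/2})$. Hence $a(s)\leqslant C\log^2(1/s)$, which suffices.
\end{proof}

Fix a small $\lambda=\lambda(n)$ which is a power of $1/2$. Given a chart $u$, we call $B=B_r(x)$ \emph{active} if
\[
\theta(u,B_{\lambda r}(y))>\tfrac12\theta(u,B)\quad\text{for some }y\in B_{2\lambda r}(x).
\]
A blow-up of active balls satisfies $\tr\hL(B_{4\lambda}(0))\geqslant\lambda^{n-2}/4$. We shall apply Lemma \ref{blow}(3) in Lemmas \ref{gap} and \ref{nu}, with dimensional constants $C_1$ that do not depend on $\lambda$. We choose $\lambda$ so small that, for these constants,
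\begin{equation}\label{active}
\text{no blow-up of active balls satisfies the hypothesis of Lemma \ref{blow}(3).}
\end{equation}

\begin{lem}[Gap]\label{gap}
Let $u$ be an $\eps$-chart on an active ball $B$, and let $b:=10^{-4}B$. Every harmonic map $g:b\to\R^{n-1}$ with $G^g_b=I$ satisfies $\Lambda^g(b)\gtrsim\theta(u,B)\,r_B^{n-2}$. In particular $\vartheta(b)\gtrsim\theta(u,B)$.
\end{lem}
\begin{proof}
Otherwise there is a blow-up of active unit balls with $\Lambda^{g_k}(b)=o(\theta_k)$. By Lemma \ref{chart}(2) on $b$, we have $g_k=\ell_ku_k+g'_k$ with $\|\nabla g'_k\|^2_{L^2(b/2)}\lesssim\theta_k$. The matrices $\ell_k$ subconverge to a matrix with orthonormal rows. After a rotation, these are the first $n-1$ coordinate vectors.

Up to constants, $g_k'/\sqrt{\theta_k}$ subconverges to a harmonic map $g'$ of bounded energy. By (F3) the squared gradients converge in $L^1_{\rm loc}$, so $\Lambda^{g_k'}/\theta_k\rightharpoonup|\Hess g'|^2\mathrm dz$. Thus $\hL^{aa}\leqslant2|\Hess g'|^2\mathrm dz\lesssim\mathrm dz$ on $b/4$ for $a<n$. This contradicts (\ref{active}).
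\end{proof}

\subsection{A linear bound for the volume defect}
\begin{prop}\label{volume}
There is a constant $L$ such that $1-\V(x,r)\lesssim\vartheta(B_{Lr}(x))$.
\end{prop}
\begin{proof}
We may assume that $\vartheta(B_{Lr}(x))$ is small. For large $L$, (F1), (F3) and (F4) then show that $B_{100r}(x)$ is $\eps$-regular. So it suffices to prove $1-\V(x,1/100)\lesssim\theta$ for a normalized $\eps$-chart $u$ on $B_1(x)$, where $\theta:=\theta(u,B_1)$.

By Lemma \ref{blow}(2) and compactness there is $C_0(n)$ with the following property. For each fixed $t\leqslant1/10$, and for $\eps$ small depending on $t$, we have $\theta(u,tB')\leqslant C_0\theta(u,B')$ for all $B'\subset B_{1/2}$. Iterating, for any prescribed $a>0$ we get
\[
\Lambda^u(B_s(y))\lesssim\theta s^{n-2-a},\qquad y\in B_{1/4},\ s\leqslant1/4 .
\]
Hence $G_{B_s(\cdot)}-G_{B_{2s}(\cdot)}$ has $L^\infty$ norm at most $C\sqrt\theta s^{-a/2}$ and $L^2$ norm at most $C\sqrt\theta s$. For small $a$, interpolation and summation over dyadic $s$ give $\|H\|_{L^{8n}(B_{1/5})}\lesssim\sqrt\theta$.

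Let $H_0$ be the convolution of $H$, in the coordinates $z$, with a fixed radial mollifier of radius $1/100$. Then $H-H_0=k*\Delta_zH$, where $k$ has compact support and a Newtonian singularity at $0$. Insert (\ref{pde}). The last term of (\ref{pde}) contributes $O(\theta)$ in $L^{3n}$, by the Calder\'on--Zygmund inequality. The dyadic piece of $k*\Lambda$ at scale $s$ has $L^1$ norm at most $C\theta s^2$. Its $L^\infty$ norm is at most $C\theta s^{-a-\Psi}$, because $u^{-1}$ is H\"older. Therefore $\|H-H_0\|_{L^{3n}}\lesssim\theta$ on $B_{1/10}(0)$. The function $E:=C|H-H_0|\sigma^{-n}$ then satisfies $\|E\|_{L^{2n}}\lesssim\theta$.

Consider the smooth metric $\bar g:=(I+H_0)^{-1}$. We have $\|H_0\|_{C^3}\lesssim\sqrt\theta$. By (\ref{pde}), $\Delta H_0$ and $\mathsf B(H_0)$ are $O(\theta)$ in $C^1$. Thus $\bar g$ has curvature $O(\sqrt\theta)$ and Ricci curvature $O(\theta)$. By the traced Riccati equation, the $\bar g$-ball of radius $1/100$ about $0$ has Euclidean volume up to $O(\theta)$.

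The function $\dist(x,\cdot)$ is continuous and Sobolev in the coordinates $z$, and its $\bar g$-gradient has length at most $1+E$. Let $e_\omega$ be the integral of $E$ along the $\bar g$-geodesic of length $1/100$ issuing from $0$ in the direction $\omega$. For almost every $\omega$, the initial segment of length $1/100-e_\omega$ lies in $u(B_{1/100}(x))$. Moreover
\[
\int e_\omega\dd\omega\lesssim\int E\,|z|^{1-n}\dd z\lesssim\theta,\qquad\m\geqslant(1-E)\,\mathrm{vol}_{\bar g}.
\]
The proposition follows.
\end{proof}

\section{A Gauss--Bonnet functional for level sets}\label{sec4}
In this section we sum energies over balls on which a harmonic map $w$ with values in $\R^{n-2}$ is non-degenerate. Throughout, $w$ is locally the first $n-2$ components of a chart.

\subsection{Definition and linearization}
Let $P$ be the orthogonal projection onto the span of the $\nabla w^a$, and let $N$ be the complementary plane field. Put $J_w:=\sqrt{\det G^w}$ and
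\[
e_a:=\sum_b(G^w)^{-1/2}_{ab}\nabla w^b,\qquad A^a:=\sum_b(G^w)^{-1/2}_{ab}\Hess w^b .
\]
For a vector field $Y$, let $e:=Y^N/|Y^N|$, and let $e'\in N$ be a unit vector orthogonal to $e$. Define
\[
Z_Y:=J_w\Big(2(\nabla_ee+\nabla_{e'}e')^N+\sum_{a\leqslant n-2}\big[(2I-P)A^ae_a-\tr((2I-P)A^a)\,e_a\big]\Big).
\]
Covariant derivatives are computed by the Leibniz rule, so $Z_Y$ is a pointwise expression in $\nabla w$, $\Hess w$, $Y$ and $\nabla Y$. Replacing $w$ by $Aw$, for an invertible constant matrix $A$, multiplies $Z_Y$ by $|\det A|$. On a smooth level surface of $w$, the divergence of $(\nabla_ee+\nabla_{e'}e')^N$ is the Gauss curvature. This explains the definition but will not be used.

\begin{lem}\label{inv}
Let $u=(w,u^{n-1},u^n)$ be an $\eps$-chart on $B$. Let $Y=\sum\ell_a\nabla u^a$ with $\ell\in L^\infty\cap W^{1,3/2}$. Suppose $(\ell_{n-1},\ell_n)$ takes values in a compact convex set that does not contain $0$. Then $Z_Y-Z_{\nabla u^{n-1}}$ is divergence free on $B/2$.
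\end{lem}
\begin{proof}
Let $Y_0$ have constant coefficients, the last two in the same convex set. Orient $N$ by the chart. The angle $\beta\in(-\pi,\pi)$ from $Y_0^N$ to $Y^N$ is a smooth function of $(G,\ell)$ whose derivatives are at most $C\sigma^{-C}$. So $\beta\in W^{1,4/3}$. Rotating the frame gives $Z_Y-Z_{Y_0}=2J_w(d\beta(e)e'-d\beta(e')e)$. Hence, for Lipschitz $\varphi$ with compact support,
\[
\int\langle Z_Y-Z_{Y_0},\nabla\varphi\rangle\dd\m=2\int(\partial_{n-1}\beta\,\partial_n\varphi-\partial_n\beta\,\partial_{n-1}\varphi)\dd z=0 .
\]
Two more steps of this kind join $Y_0$ to $\nabla u^{n-1}$.
\end{proof}

For Lipschitz $\varphi$ supported in $B/2$, define
\[
\K(\varphi):=-\int\langle Z_{\nabla u^{n-1}},\nabla\varphi\rangle\dd\m .
\]
This number depends only on $w$. Indeed, take two charts extending $w$ and normalize both on a small common ball. By Lemma \ref{chart}(2) and (3), their transition matrix is uniformly close to a constant orthogonal matrix, so Lemma \ref{inv} applies. By partitions of unity, $\K$ is a linear functional on any union of such half balls.

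\begin{lem}\label{lin}
Let $u=(w,u^{n-1},u^n)$ be a normalized $\eps$-chart on $B_1$. For $\varphi$ as above,
\begin{equation}\label{Klin}
\K(\varphi)=\int\varphi\dd\Lambda^u-\kappa\int\varphi\tr G\dd\m-\int\langle Z',\nabla\varphi\rangle\dd\m,\qquad|Z'|\lesssim|H||\Hess u|\sigma^{-C}.
\end{equation}
Along a blow-up there is a function $f$ with $|f|\lesssim1$ such that, for $\phi\in C_c^\infty(B_{1/4}(0))$,
\begin{equation}\label{Klim}
\K(\phi(u_k))/\theta_k\to\int\phi\dd\tr\hL+\int\phi f\dd z .
\end{equation}
\end{lem}
\begin{proof}
Let $h^i_{jk}:=\Hess u^i(\nabla u^j,\nabla u^k)$. All fields below have the form $\sum b(G)h^i_{jk}\nabla u^l$, where the coefficients are smooth in $G>0$ and bounded by $C\sigma^{-C}$. We write $\equiv$ if the coefficients of two such fields agree at $G=I$.

Put $X^{ij}:=h^i_{ij}\nabla u^j-h^i_{jj}\nabla u^i$, without summation. By the definition of $Z$,
\[
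Z_{\nabla u^{n-1}}\equiv2X^{n-1,n}+\sum_{a,b\leqslant n-2}X^{ab}+2\sum_{a\leqslant n-2<j}X^{aj}.
\]
For $i\neq j$, the coefficients of $X^{ij}$ and $X^{ji}$ add up to $2$. With $\xi_a$ as in the proof of Lemma \ref{chart},
\[
X^{ij}-X^{ji}\equiv J(\partial_iG^{ij}\,\xi_j-\partial_jG^{ij}\,\xi_i),
\]
and the right hand side is divergence free. Finally,
\[
\sum_{i,j}X^{ij}\equiv\tfrac12\nabla\tr G-\sum_i(\tr\Hess u^i)\nabla u^i=\tfrac12\nabla\tr G .
\]
This proves (\ref{Klin}), with a field $Z'$ whose coefficients vanish at $G=I$.

Along a blow-up, these coefficients divided by $\sqrt{\theta_k}$ converge strongly, in some $L^q$ with $q>2$, to linear functions of $h$. Also, weakly in $L^p$ for every $p<2$,
\begin{equation}\label{chr}
h^i_{jl}/\sqrt{\theta_k}\rightharpoonup\Gamma^i_{jl}:=\tfrac12(\partial_jh^{il}+\partial_lh^{ij}-\partial_ih^{jl}).
\end{equation}
So $Z'/\theta_k$ converges weakly to a smooth field with bounded divergence. This gives (\ref{Klim}).
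\end{proof}

Fix $c_1>0$, on which the constants in the rest of this section may depend. We say that $w$ is \emph{admissible} on $B$ if it extends to an $\eps$-chart on $B$ and $c_1I\leqslant G^w_B\leqslant c_1^{-1}I$.

\begin{lem}\label{local}
Let $w$ be admissible on $B$. Let $\varphi$ be supported in $B/10$, with $|\nabla\varphi|\lesssim r_B^{-1}$. Then
\begin{equation}\label{Kup}
|\K(\varphi)|\lesssim e(B)+\Lambda^w(B).
\end{equation}
Suppose also that $\varphi\geqslant0$, and that $\varphi\gtrsim1$ on a ball $B'\subset B/10$ with $r_{B'}\geqslant r_B/100$. For every $\eta>0$ there is $C_\eta$ such that, if $\eps$ is small depending on $\eta$,
\begin{equation}\label{Klow}
c\,e(B')\leqslant\K(\varphi)+\eta\,e(B)+C_\eta\big(\Lambda^w(B)+\kappa r_B^n\big).
\end{equation}
Here $c$ does not depend on $\eta$.
\end{lem}
\begin{proof}
We may assume that $r_B=1$ and that $w$ is normalized. By Lemma \ref{chart}(2), $w$ is close to $n-2$ orthonormal combinations of a chart that nearly attains $\vartheta(B)$. Adjoining the two remaining combinations gives a chart $u$ extending $w$, with $\theta(u,B)\lesssim\vartheta(B)+\Lambda^w(B)$. Now (\ref{Klin}), (\ref{sob}) and Lemma \ref{chart}(1) give (\ref{Kup}).

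Suppose (\ref{Klow}) fails for a fixed $\eta$, along a sequence with $\eps_k\to0$ and $C_\eta=k$. By (\ref{Kup}), $\Lambda^w(B)+\kappa=o(\vartheta(B))$, and $\theta_k$ is comparable to $\vartheta(B)$. Pass to a blow-up. In (\ref{chr}) we then have $\Gamma^a=0$ for $a\leqslant n-2$.

The tensor $R_{ijlm}:=\partial_l\Gamma^i_{jm}-\partial_m\Gamma^i_{jl}$ is the linearized curvature of $h$, so it has the symmetries of a curvature tensor. It vanishes as soon as one index is at most $n-2$. Its Ricci contraction vanishes by Lemma \ref{blow}(1). Hence $R=0$. Consequently $\Gamma^i=\Hess f^i$ for harmonic functions $f^i$, with $f^a=0$ for $a\leqslant n-2$. Moreover $h^{ij}-\partial_if^j-\partial_jf^i$ is constant.

By (F3), choose harmonic maps $f_k\to f$ on $B_{3/10}$ whose first $n-2$ components vanish. Normalize $u_k':=u_k-\sqrt{\theta_k}f_k$ on $B_{1/4}$. These charts extend $w$, up to a matrix $I+o(1)$. They satisfy $\theta(u_k',B_{1/4})\lesssim\theta_k$, and $H_k'/\sqrt{\theta_k}\to0$ in $L^1$. By (\ref{sob}), the convergence also holds in $L^q(B_{1/8})$ for some $q>2$. So (\ref{Klin}), applied to $u_k'$, gives
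\[
\K(\varphi)=\int\varphi\dd\Lambda^{u_k'}+o(\theta_k)\geqslant c\,e(B')-o(\theta_k).
\]
This is a contradiction.
\end{proof}

\subsection{Summation over Whitney balls}
Let $c_0:=10^{-4}$, and let $\rho>0$ be a $c_0$-Lipschitz function. A \emph{Whitney net} is a maximal set of points $y$ for which the balls $W_y/100$ are disjoint, where $W_y:=B_{\rho(y)}(y)$. The balls $W_y/40$ cover, and the $W_y$ split into boundedly many separated families. Choose a partition of unity $\{\varphi_y\}$ with $\varphi_y$ supported in $W_y/10$, $\varphi_y\gtrsim1$ on $W_y/20$, and $|\nabla\varphi_y|\lesssim1/\rho(y)$.

For a finite subset $\Y$ of the net, put $\varphi_\Y:=\sum_{y\in\Y}\varphi_y$. Let $\partial\Y$ be the set of $y\in\Y$ such that $10W_y$ contains a net point outside $\Y$. The gradient of $\varphi_\Y$ is supported in the balls $W_y$ with $y\in\partial\Y$.

\begin{prop}\label{sum}
If $w$ is admissible on $W_y$ for all $y\in\Y$, then
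\[
\sum_{y\in\Y}e(W_y)\lesssim|\K(\varphi_\Y)|+(\Lambda^w+\kappa\m)\Big(\bigcup_{y\in\Y}W_y\Big)+\sum_{y\in\partial\Y}e(W_y).
\]
\end{prop}
\begin{proof}
Let $e_y^-$ be the supremum of $e(B')$ over $B'\subset W_y/20$ with $r_{B'}\geqslant\rho(y)/100$. By Lemma \ref{glue} with $L=50$, $e(W_y)\lesssim\sum_{y'\in10W_y}e^-_{y'}$. Use this for $y\in\Y\setminus\partial\Y$. Then sum (\ref{Klow}) over $\Y$, and take $\eta$ small enough to absorb the terms $\eta\,e(W_y)$.
\end{proof}

Given a separated family $\fB=\{B_{s_i}(x_i)\}$ of $\eps$-regular balls, put
\[
\rho_\fB(y):=c_0\min_i\big(\dist(y,x_i)+s_i\big).
\]
On $B_{5s_i}(x_i)$ we have $c_0s_i\leqslant\rho_\fB\leqslant6c_0s_i$. Suppose that $\rho\leqslant\rho_\fB$, that $\rho$ is comparable to $s_i$ on each $B_{5s_i}(x_i)$, and that $\Y$ contains all net points in these balls. Then Lemma \ref{glue} gives
\begin{equation}\label{famsum}
\sum_{B\in\fB}e(B)\lesssim\sum_{y\in\Y}e(W_y).
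\end{equation}

\begin{cor}\label{pack}
Let $u=(w,u^{n-1},u^n)$ be a normalized $\eps$-chart on $B_1$. Let $\fB$ be a separated family lying in $B_{1/10}$, with $G^w_B\gtrsim I$ for all $B\in\fB$. Then $\sum_{B\in\fB}e(B)\lesssim\theta(u,B_1)$.
\end{cor}
\begin{proof}
Take $\rho=\rho_\fB$, and let $\Y$ consist of the net points in $B_{1/5}$. By (\ref{compare}), $w$ is admissible on each $W_y$. On $\partial\Y$ we have $\rho\gtrsim1$. So $\partial\Y$ has boundedly many points, each with $e(W_y)\lesssim\theta(u,B_1)$, and $|\nabla\varphi_\Y|\lesssim1$. Apply (\ref{Klin}), Proposition \ref{sum} and (\ref{famsum}).
\end{proof}

\section{The energy estimate on almost Euclidean balls}\label{sec5}
We now remove the non-degeneracy assumption from Corollary \ref{pack}.

\begin{thm}\label{reg}
Let $B_0$ be $\eps$-regular, and let $\fB$ be a separated family lying in $B_0/100$. Then $\sum_{B\in\fB}e(B)\lesssim e(B_0)$.
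\end{thm}

Fix $\fB$. For a ball $B\subset B_0$, let $F(B)$ be the sum of the energies of the members of $\fB$ that lie in $B/100$. Put
\[
A:=\sup_{B\subset B_0}F(B)/e(B).
\]
This is finite, since $\fB$ is finite and $\kappa>0$. We shall prove that $A\leqslant C+\Psi A$.

\subsection{Cells}
Let $u=(w,u^{n-1},u^n)$ be a normalized $\Psi$-chart on a ball in $B_0$, rescaled to be $B_1$. Put $\theta:=\theta(u,B_1)$ and $r_j:=\lambda^j$.

For each $j\geqslant1$, take a maximal $r_{j+1}$-separated subset of $B_{1/50}$. Partition $B_{1/50}$ into Borel \emph{cells} $Q\subset B_{r_{j+1}}(x_Q)$ of level $j$, one for each point $x_Q$ of this set. The partitions need not be nested. We write
\[
r_Q:=r_j,\qquad B_Q:=B_{r_j}(x_Q),\qquad b_Q:=10^{-4}B_Q,\qquad\theta_Q:=\theta(u,B_Q).
\]
A cell $Q$ is active if $B_Q$ is. Let $Q_j(x)$ be the cell of level $j$ containing $x$, and put
\[
\theta_j(x):=\theta_{Q_j(x)},\qquad G_j(x):=G_{B_{Q_j(x)}},\qquad U_{j,i}(x):=\sum_{j\leqslant l<i}\theta_l(x).
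\]
We always have $\theta_j\leqslant\Psi$ and $\theta_{j+1}\lesssim\theta_j$. If $Q_j(x)$ is not active, then $\theta_{j+1}\leqslant\theta_j/2$. Together with Lemma \ref{basic}(3), this gives
\begin{equation}\label{chain}
U_{j,i}\leqslant\Psi+C\sum_{\substack{j\leqslant l<i\\ Q_l\text{ active}}}\theta_l,\qquad
\big|G_j^{-1/2}G_iG_j^{-1/2}-I\big|\leqslant\Psi+CU_{j,i}.
\end{equation}

Let $\mathcal Q(j,M)$ be the set of cells, of any level $i>j$, that contain a point $x$ with $U_{j,i}(x)\leqslant M$. We claim that
\begin{equation}\label{overlap}
\sum_{Q\in\mathcal Q(j,M)}\theta_Q\chi_{B_Q}\lesssim M .
\end{equation}
Fix $y$, and consider finitely many of these cells with $y\in B_Q$. Let $i$ be the largest of their levels, and let $x$ be a corresponding point. There are boundedly many such cells of each level $l\leqslant i$. Each satisfies $B_Q\subset B_{4r_l}(x)$, and hence $\theta_Q\lesssim\theta_{l-1}(x)$. Summing over $l$ proves (\ref{overlap}).

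Denote by $\mu_Q$ the least eigenvalue of $G^w_{B_Q}$.

\begin{lem}\label{stop}
There is a finite set $\mathcal S$ of active cells, with $1/4\leqslant\mu_Q\leqslant1/3$ and with the balls $10b_Q$ disjoint, which has the following property. Every $B\in\fB$ lying in $B_{1/100}$ either satisfies $G^w_B\geqslant I/8$, or lies in $B_Q/100$ for some $Q\in\mathcal S$.
\end{lem}
\begin{proof}
Suppose $G^w_B\geqslant I/8$ fails, and let $x$ be the center of $B$. As $r_j$ decreases to $r_B$, the number $\mu_{Q_j(x)}$ moves from $1-\Psi$ to below $1/7$. By (\ref{chain}), it changes by at most $\Psi$ in one step, and by at most $\Psi$ along a run of inactive cells. So some active $Q=Q_j(x)$ has $\mu_Q\in[1/4,1/3]$. By (\ref{compare}), $r_B\leqslant\Psi r_Q$, and so $10B\subset b_Q$. Apply Vitali's lemma to the balls $10b_Q$.
\end{proof}

Fix an integer $j_*$ larger than all levels in $\mathcal S$. Take a Whitney net for
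\[
\rho(y):=c_0\inf\big\{\dist(y,x)+s:\ B_s(x)\subset B_{1/10},\ s\geqslant\eps r_{j_*},\ G^w_{B_s(x)}\geqslant I/8\big\},
\]
and define a measure on $B_{1/20}$ by
\[
\nu_w:=\Lambda^w+\sum_ye(W_y)\,\delta_y .
\]
By (\ref{compare}), $w$ is admissible on these Whitney balls, and $\rho\leqslant\Psi$ on $B_{1/20}$. Corollary \ref{pack} gives $\nu_w(B_{1/20})\lesssim\theta$.

\begin{lem}\label{nu}
Let $Q$ be an active cell, and assume one of the following.
\begin{enumerate}
\item[$(a)$] $\nu=\Lambda^u$ and $G_{B_Q}\geqslant I/4$.
\item[$(b)$] $\nu=\nu_w$, $\mu_Q\geqslant1/4$, and the level of $Q$ is at most $j_*$.
\end{enumerate}
Then $\nu(b_Q)$ is comparable to $\theta_Qr_Q^{n-2}$. The upper bound holds for inactive cells as well. Moreover, there is a harmonic map $\Phi_Q:2B_Q\to\R^{n-2}$, with bounded gradient and with Gram matrix $\Psi$-close to $I$ in mean, such that
\[
\theta_Q\,\Lambda^{\Phi_Q}(B_Q)\lesssim\int_{b_Q}\D(y,r_Q)\dd\nu(y).
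\]
\end{lem}
\begin{proof}
The upper bound is clear in case $(a)$. In case $(b)$ we have $\rho\leqslant\Psi r_Q$ on $B_Q$, and Corollary \ref{pack} applies on $B_Q$.

For the other assertions we argue by contradiction, along a blow-up of the balls $B_Q$. By Lemma \ref{split}, it suffices to show that the limit of $\nu/(\theta_Qr_Q^{n-2})$ on the open ball $b:=B_{10^{-4}}(0)$ is spread. Suppose that it is concentrated on an $(n-3)$-plane $\Pi$.

In case $(a)$, $\hL$ vanishes on $b\setminus\Pi$. In case $(b)$, let $\phi\in C_c^\infty(b\setminus\Pi)$, and let $\varphi$ be its composition with the rescaled normalized chart. By (\ref{Kup}),
\[
|\K(\varphi)|\leqslant\sum_y|\K(\varphi\varphi_y)|\leqslant C(\phi)\sum_{W_y\cap\,\mathrm{supp}\,\varphi\neq\emptyset}\big(e(W_y)+\Lambda^w(W_y)\big)=o(\theta_Qr_Q^{n-2}).
\]
By (\ref{Klim}), $\tr\hL\lesssim\mathrm dz$ on $b\setminus\Pi$. In both cases $\tr\hL(b\cap\Pi)=0$ by Lemma \ref{blow}(2). So $\tr\hL\lesssim\mathrm dz$ on $b$, which contradicts (\ref{active}).
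\end{proof}

By Lemma \ref{drop}, $\sum_j\D(y,r_j)\leqslant\Psi$ for every $y\in B_1$. The balls $b_Q$ of a given level have bounded overlap. Summing over the cells in either case of Lemma \ref{nu}, we get
\begin{equation}\label{carleson}
\sum_Q\theta_Q\,\Lambda^{\Phi_Q}(B_Q)\leqslant\Psi\theta .
\end{equation}

\subsection{Non-degeneration of $n-2$ directions}
\begin{prop}\label{aligned}
$F(B_1)\lesssim\theta+A\big(\Lambda^w(B_1)+\Psi\theta\big)$.
\end{prop}
\begin{proof}
Let $\nu=\nu_w$. Call $x\in B_{1/50}$ \emph{bad} if $\mu_{Q_j(x)}<1/2$ for some $j\leqslant j_*$. Let $j(x)$ be the first such level, and put $j(x):=j_*$ if $x$ is not bad. The cells $Q_j(x)$ with $j\leqslant j(x)$ have $\mu_Q\geqslant1/4$. For a map $f$, put $a_i^f(x):=r_i^{2-n}\Lambda^f(B_{Q_i(x)})$. We claim that
\begin{equation}\label{I}
\mathcal I:=\int_{B_{1/50}}\sum_{i\leqslant j(x)}a^w_i(x)\dd\nu(x)\lesssim\Lambda^w(B_1)+\Psi\theta .
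\end{equation}

Let $M\geqslant1$ be a constant to be chosen. The upper bound in Lemma \ref{nu} and (\ref{overlap}) show that the terms with $U_{1,i}(x)\leqslant M$ contribute at most $CM\Lambda^w(B_1)$. Let $\mathcal I'$ be the contribution of the remaining terms. For each of those, (\ref{chain}) gives
\begin{equation}\label{weights}
\sum\big\{\theta_j(x):\ j<i,\ Q_j(x)\text{ active},\ U_{j,i}(x)\leqslant M\big\}\gtrsim M .
\end{equation}

Let $Q=Q_j(x)$ be active, with $j<j(x)$. On $B_Q$, write $w=w_Q+v_Q$. Here $w_Q$ is the projection of $w$ onto the span of the components of $\Phi_Q$, for the Dirichlet product on $b_Q$. Its coefficients are bounded. Apply Lemma \ref{gap} to the map formed by $\Phi_Q$ and one normalized component of $v_Q$. Since $\nabla v_Q$ is bounded, we obtain
\[
\theta_Q\fint_{b_Q}|\nabla v_Q|^2\lesssim r_Q^{2-n}\big(\Lambda^{v_Q}+\Lambda^{\Phi_Q}\big)(B_Q)\lesssim a_j^w(x)+r_Q^{2-n}\Lambda^{\Phi_Q}(B_Q).
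\]
Lemma \ref{basic}(2) then yields
\begin{equation}\label{vpart}
\theta_Q\sum_{i>j}a_i^{v_Q}(x)\lesssim a^w_j(x)+r_Q^{2-n}\Lambda^{\Phi_Q}(B_Q).
\end{equation}
For $w_Q$ we use (\ref{overlap}) again:
\begin{equation}\label{wpart}
\int_Q\ \sum_{\substack{j<i\leqslant j(x)\\U_{j,i}(x)\leqslant M}}a_i^{w_Q}(x)\dd\nu(x)\lesssim M\Lambda^{\Phi_Q}(B_Q).
\end{equation}

Multiply $a_i^w\leqslant2a_i^{v_Q}+2a_i^{w_Q}$ by $\theta_Q$. Sum over $i$ and over the levels $j$ in (\ref{weights}), and integrate. By (\ref{vpart}), (\ref{wpart}) and (\ref{carleson}),
\[
M\mathcal I'\leqslant C\mathcal I+CM\sum_Q\theta_Q\Lambda^{\Phi_Q}(B_Q)\leqslant C\mathcal I+M\Psi\theta,
\]
with $C$ independent of $M$. Since $\mathcal I$ is finite, the choice $M=2C$ proves (\ref{I}).

By Lemma \ref{basic}(3), $\sum_{i\leqslant j(x)}a_i^w(x)\gtrsim1$ at every bad point. By (\ref{compare}), all points of $b_Q$ are bad when $Q\in\mathcal S$. Therefore Lemma \ref{nu} gives
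\[
\sum_{Q\in\mathcal S}e(B_Q)\leqslant\sum_{Q\in\mathcal S}\theta_Qr_Q^{n-2}\lesssim\sum_{Q\in\mathcal S}\nu(b_Q)\lesssim\mathcal I .
\]
By Lemma \ref{stop} and Corollary \ref{pack}, $F(B_1)\leqslant C\theta+A\sum_{\mathcal S}e(B_Q)$. This completes the proof.
\end{proof}

Proposition \ref{aligned} is useful when $\Lambda^w(B_1)$ is much smaller than $\theta$. By (\ref{carleson}), the maps $\Phi_Q$ have this property on average.

\begin{proof}[Proof of Theorem \ref{reg}]
Take any ball in $B_0$, rescale it to $B_1$, and choose $u$ with $\theta\leqslant2\vartheta(B_1)$. The members $B$ of $\fB$ with $G_B\geqslant I/2$ satisfy $e(B)\lesssim(\Lambda^u+\kappa\m)(B)$. They contribute at most $C\theta$ to $F(B_1)$. Let $F'$ be the contribution of the others.

Choose a dimensional constant $\eta>0$ so that, by (\ref{chain}), $U_{1,j}(x)\leqslant\eta$ implies $G_j(x)\geqslant3I/4$. Let $\mathcal Q$ be the set of active cells in $\mathcal Q(1,\eta)$. Let $x$ be the center of a ball $B$ counted in $F'$. By (\ref{compare}), $U_{1,j}(x)\leqslant\eta$ forces $r_B\leqslant\Psi r_j$. Hence $U_{1,j}(x)$ eventually exceeds $\eta$, and $B$ lies in $B_{Q_j(x)}/100$ until it does. By (\ref{chain}), the cells $Q\in\mathcal Q$ for which $B$ lies in $B_Q/100$ therefore satisfy $\sum\theta_Q\gtrsim1$. It follows that
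\[
F'\lesssim\sum_{Q\in\mathcal Q}\theta_QF(B_Q).
\]

For $Q\in\mathcal Q$, complete the map $\Phi_Q$ of Lemma \ref{nu}$(a)$ to a chart $u_Q$ on $B_Q$, using two combinations of the components of $u$. Then $\theta(u_Q,B_Q)\lesssim\theta_Q+r_Q^{2-n}\Lambda^{\Phi_Q}(B_Q)$. Proposition \ref{aligned}, applied to $u_Q$, gives
\[
F(B_Q)\lesssim(1+\Psi A)\,\theta_Qr_Q^{n-2}+(1+A)\,\Lambda^{\Phi_Q}(B_Q).
\]
By Lemma \ref{nu} and (\ref{overlap}),
\[
\sum_{Q\in\mathcal Q}\theta_Q^2r_Q^{n-2}\lesssim\sum_{Q\in\mathcal Q}\theta_Q\Lambda^u(b_Q)\lesssim\theta .
\]
Together with (\ref{carleson}), this shows $F(B_1)\leqslant(C+\Psi A)\,e(B_1)$. Hence $A\leqslant C+\Psi A$, and so $A\leqslant2C$.
\end{proof}

\begin{cor}\label{reduce}
Let $u=(w,u^{n-1},u^n)$ be a normalized $\eps$-chart on $B_1$, and let $\fB$ be a separated family lying in $B_{1/100}$. There is a separated family $\fB'$ lying in $B_{1/10}$, with $G^w_B\geqslant I/8$ for all $B\in\fB'$, such that $\sum_{\fB}e(B)\lesssim\sum_{\fB'}e(B)$.
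\end{cor}
\begin{proof}
For $Q\in\mathcal S$, Theorem \ref{reg} and Lemma \ref{gap} give $F(B_Q)\lesssim e(b_Q)$. By Lemma \ref{stop}, one of the families $\{b_Q:Q\in\mathcal S\}$ and $\{B\in\fB:G_B^w\geqslant I/8\}$ will do.
\end{proof}

\section{Proof of the main results}\label{sec6}
For a finite family $\fB$ of disjoint balls, let
\[
\mathsf F:=\sum_{B\in\fB}\vartheta(B)\,r_B^{-2}\,\chi_B\,\m .
\]

\begin{prop}\label{global}
For every $V\in(0,1)$ there are $\delta,C>0$, depending only on $n$ and $V$, with the following property. Suppose that $\kappa\leqslant\delta$, that $\V(x_0,1)\geqslant V$, and that $X$ has no boundary in $B_1(x_0)$. If the balls $\delta^{-1}B$, $B\in\fB$, are disjoint, then $\mathsf F(B_\delta(x_0))\leqslant C$.
\end{prop}
\begin{proof}
Members of radius at least $\delta$ contribute at most $\delta^{-2}\m(B_\delta(x_0))$. So Theorem \ref{reg} proves the assertion for $V$ close to $1$. Let $V_*<1$ be the infimum of the values of $V$ for which it holds, and suppose that $V_*>0$. Take counterexamples with $V_k\uparrow V_*$, $\delta_k\to0$ and $\mathsf F(B_{\delta_k}(x_0))\to\infty$. We omit the index $k$, and $o(1)$ refers to $k\to\infty$.

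\smallskip\noindent\emph{Step 1. Choice of a ball.}
Start with $B=B_\delta(x_0)$. Whenever possible, replace $B$ by a ball centered in $10B$, of at most half the radius, for which the ratio $\mathsf F(B)/r_B^{n-2}$ is at least doubled. The process stops because $\mathsf F$ has bounded density. The centers stay in $B_{20\delta}(x_0)$. Rescale the last ball to $B_1$, and put
\[
A:=\mathsf F(B_1)\to\infty,\qquad\nu:=A^{-1}\mathsf F\llcorner B_1 .
\]
Then $\nu$ is a probability measure with $\nu(B_s(x))\lesssim s^{n-2}$ for all $x$ and $s$. Moreover $\kappa\to0$. On balls exhausting the space there is no boundary, and by Bishop--Gromov all volume ratios there are at least $V_*-o(1)$.

\smallskip\noindent\emph{Step 2. Heavy balls.}
Fix a small $\gamma>0$. For $x\in B_1$ and $s\leqslant1$, call $(x,s)$ \emph{heavy} if $\nu(B_{5s}(x))\geqslant\gamma s^{n-2}$. Rescale any sequence of heavy pairs to $s=1$, and pass to a limit of the spaces and of the measures $s^{2-n}\nu$.

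Near a limit point of density greater than $V_*$, the definition of $V_*$ bounds the rescaled $\mathsf F$. So the limit measure vanishes there. Every point of its support therefore has $\V\equiv V_*$, and is a vertex by (F1). The limit measure is non-zero and gives mass $O(t^{n-2})$ to balls of radius $t$. Hence it is spread, and the set of vertices has dimension at least $n-2$. By (F2) and $V_*<1$, the limit space is
\[
\mathcal C:=\R^{n-2}\times C(S^1),
\]
with cone angle $2\pi V_*$. Its axis $\R^{n-2}\times\{o\}$ passes within distance $5$ of the base point.

By a diagonal argument we may choose $L=L_k\to\infty$ so slowly that the following holds for every heavy $(x,s)$. Outside a set of $\nu$-measure $o(s^{n-2})$, all $y\in B_{5s}(x)$ satisfy $\V(y,s/L)\leqslant V_*+1/L$. Let $\D'(y,s)$ equal $\D(y,s)$ when this inequality holds, and $0$ otherwise. Put $s_j:=2^{-j}$ and
\[
D_j(x):=s_j^{2-n}\int_{B_{5s_j}(x)}\D'(y,s_j)\dd\nu(y).
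\]
By Lemma \ref{drop}, $\sum_{j\geqslant0}\D'(y,s_j)=o(1)$ uniformly in $y$. Fubini's theorem and the growth bound on $\nu$ give $\int\sum_jD_j\dd\nu=o(1)$. So there is a set $\mathcal G\subset B_1$, with $\nu(\mathcal G)\to1$, on which $\sum_jD_j=o(1)$ uniformly.

Let $s(x)$ be the supremum of those $s\leqslant1$ for which $(x,s)$ is not heavy. For each $k$, this function has a positive lower bound. Moreover
\begin{equation}\label{light}
\nu(B_{5s(x)}(x))\leqslant\gamma\,s(x)^{n-2}.
\end{equation}

\smallskip\noindent\emph{Step 3. A non-degenerate splitting map.}
The pairs $(x,1)$ are heavy, so the spaces converge to $\mathcal C$. Choose harmonic maps $w:B_{1000}\to\R^{n-2}$ converging to the projection onto the axis. For $x\in\mathcal G$, put $a_j:=s_j^{2-n}\Lambda^w(B_{10s_j}(x))$. Then $a_0=o(1)$. Constants in this step may depend on $\gamma$.

Let $s_j>s(x)$ and $B:=B_{10s_j}(x)$. By Lemma \ref{split} and compactness, there is a harmonic map $\Phi$ on $2B$, close to the projection after rescaling, with $s_j^{2-n}\Lambda^\Phi(B)\lesssim D_j(x)$. Every harmonic $g$ that is orthogonal to the components of $\Phi$, for the Dirichlet product on $B$, satisfies
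\[
\fint_B|\nabla g|^2\lesssim s_j^{2-n}\Lambda^g(B).
\]
Otherwise, normalize $g$ and apply the Poincar\'e inequality to $|\nabla g|$ and to $\langle\nabla g,\nabla\Phi^a\rangle$. In the limit we get $n-1$ harmonic functions with orthonormal gradients near a point of the axis of $\mathcal C$. This contradicts (F4).

Decompose $w$ into its projection onto the span of $\Phi$ and an orthogonal remainder. Lemma \ref{basic}(2), applied to the remainder, gives for every integer $M$
\[
\sum_{i=j+1}^{j+M}a_i\leqslant Ca_j+C_MD_j(x),
\]
with $C$ independent of $M$. Sum over $j$ and take $M\geqslant2C$. We obtain
\[
\sum_{s_j>s(x)}a_j\lesssim a_0+\sum_jD_j(x)=o(1).
\]
By Lemma \ref{basic}(3), $G^w$ is $o(1)$-close to $I$ in mean on $B_s(x)$, uniformly for $x\in\mathcal G$ and $s(x)\leqslant s\leqslant1$. By (F4), in every rescaled limit at these scales $w$ converges to the projection onto the axis, up to an isometry of $\R^{n-2}$.

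\smallskip\noindent\emph{Step 4. The central part.}
Define the $1$-Lipschitz function
\[
\tau(y):=\inf_{x\in\mathcal G}\big(\dist(x,y)+s(x)\big).
\]
Let $y\in B_3$ and $\tau(y)\leqslant s\leqslant100$. At scale $s$ around $y$, the space is $o(1)$-close to $\mathcal C$, and $w$ is $o(1)$-close to the projection. Let $\alpha(y,s)$ be the distance from $y$ to the axis in such an approximation. It is at most $Cs$, and it is determined up to $o(s)$. Put $\alpha(y):=\alpha(y,\tau(y))$. Comparing scales with bounded ratio, and then letting the ratio grow, we get $\alpha(y,s)\leqslant\alpha(y)+o(s)$.

Call $y$ \emph{central} if $\alpha(y)\leqslant\tau(y)/100$. Let $y_i\in B_3$ be central, let $\tau(y_i)\leqslant t_i\leqslant5$, and suppose the balls $B_{t_i/10}(y_i)$ are disjoint. Consider two of the points at the scale $10\dist(y_i,y_l)$. Their distances from the axis add up to at most $(1/10+o(1))\dist(y_i,y_l)$. Hence $|w(y_i)-w(y_l)|\geqslant\dist(y_i,y_l)/2$. The Euclidean balls $B_{t_i/20}(w(y_i))$ are therefore disjoint, and
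\begin{equation}\label{content}
\sum_it_i^{n-2}\leqslant C(n).
\end{equation}
On $\mathcal G$ we have $\tau(x)\leqslant s(x)$. By Vitali's lemma, (\ref{light}) and (\ref{content}), the central points of $\mathcal G$ are covered by balls of total $\nu$-measure at most $C(n)\gamma$. We fix $\gamma$ so that $C(n)\gamma\leqslant1/2$.

\smallskip\noindent\emph{Step 5. The remaining part.}
Let $\fB_1$ consist of the members of $\fB$ that contain a non-central point of $B_1$. We shall show that $\sum_{\fB_1}e(B)$ stays bounded. Then $1=\nu(B_1)\leqslant o(1)+1/2+C/A$, which is the desired contradiction.

First, $r_B=o(\tau(y))$ whenever $B\in\fB$ and $y\in B\cap B_1$. Otherwise, since $\delta\to0$, the ball $B_{12\tau(y)}(y)$ meets no other member of $\fB$, and so it has $\mathsf F$-measure $O(\tau(y)^{n-2})$. But by the definition of $\tau$, its $\mathsf F$-measure is at least $c\gamma A\tau(y)^{n-2}$.

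Let $\Omega:=\{y\in B_3:\alpha(y)\geqslant\tau(y)/1000\}$. Fix $\eps$ so small that the results of Sections \ref{sec4} and \ref{sec5} apply. The cone $\mathcal C$ is flat away from its axis. So there is a small constant $c_2$ such that, for large $k$ and $y\in\Omega$, the ball $O_y:=B_{c_2\tau(y)}(y)$ carries an $\eps$-chart $(w,v_y,v_y')$. We take this chart $o(1)$-close to orthonormal affine coordinates, in which $v_y$ corresponds to the outward radial direction at $y$.

Cover the centers of $\fB_1$ by balls $O_y/200$, with $y$ among these centers and with the balls $O_y/1000$ disjoint. These $O_y$ split into boundedly many disjoint families. Apply Corollary \ref{reduce} in each $O_y$. It remains to bound $\sum_{\fB_2}e(B)$ for a single separated family $\fB_2$, each of whose members lies in some $O_y/10$ and satisfies $G^w_B\geqslant I/9$. The centers of $\fB_2$ belong to $B_2$ and satisfy $\alpha\geqslant\tau/200$.

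Take a Whitney net for $\rho:=\min\{\rho_{\fB_2},\,c_0c_2\tau/100\}$, and let $\Y$ consist of the net points in $\Omega$. By (\ref{compare}), $w$ is admissible on $W_y$ for $y\in\Y$. Moreover (\ref{famsum}) holds for $\fB_2$.

A point $y\in\partial\Y$ either lies outside $B_{5/2}$ or satisfies $\alpha(y)\leqslant\tau(y)/500$. In both cases its distance from the centers of $\fB_2$ is at least $\tau(y)/1000$. Hence $\rho(y)$ is comparable to $\tau(y)$. There are boundedly many points of the first kind, and those of the second kind are central. Thus (\ref{content}) gives
\[
\sum_{y\in\partial\Y}\rho(y)^{n-2}\lesssim1 .
\]

It remains to bound $\K(\varphi_\Y)$. Cover $\bigcup_\Y W_y$ by balls $O_y/100$, $y\in\Omega$, with bounded overlap. Take a subordinate partition of unity with $|\nabla\psi_y|\lesssim1/\tau(y)$, and put
\[
Y:=\sum\psi_y\nabla v_y .
\]
On overlapping balls, $|\nabla(v_{y'}-v_y)|\leqslant Cc_2+o(1)$. For small $c_2$, Lemma \ref{chart}(3) shows that in each chart the coefficients of $Y$ are uniformly close to those of $\nabla v_y$. By Lemma \ref{inv}, the single field $Z_Y$ therefore computes $\K$ on the whole region. In each chart,
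\[
|Z_Y|\lesssim(|\nabla Y|+|\Hess w|)\,\sigma^{-C}.
\]
So $\int_{W_y}|Z_Y|\dd\m\lesssim\rho(y)^{n-1}$ for $y\in\partial\Y$. Consequently
\[
|\K(\varphi_\Y)|\leqslant\int|Z_Y||\nabla\varphi_\Y|\dd\m\lesssim\sum_{y\in\partial\Y}\rho(y)^{n-2}\lesssim1 .
\]
Proposition \ref{sum} and (\ref{famsum}) now bound $\sum_{\fB_2}e(B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{mm}]
Assume first that $n\geqslant3$, and take $\kappa:=|K|+1$. By Bishop--Gromov, $\V(x,t)\geqslant V(K,n,v)>0$ for $x\in B_{3/2}(x_0)$ and $t\leqslant1$. Apply Proposition \ref{global}, after rescaling, on boundedly many balls of a fixed small radius. This gives $\delta$ and $C$, depending on $K,n,v$, such that $\sum_\fB e(B)\leqslant C$ for every finite family of balls $B\subset B_{3/2}(x_0)$ with $r_B\leqslant1$ and with the $\delta^{-1}B$ disjoint.

We may assume that $r$ is small. Let $L$ be as in Proposition \ref{volume}. If $\{x_i\}$ is $r$-separated, the balls $B_{Lr}(x_i)$ split into boundedly many such families. Since
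\[
-Cr^2\leqslant1-\V(x_i,r)\lesssim\vartheta(B_{Lr}(x_i)),
\]
we obtain (\ref{main2}).

If $n=2$, apply this result to $X\times\R$ and the points $(x_i,lr)$, where $l\in\mathbb Z$ and $|lr|\leqslant1/10$, using boundedly many rescaled balls. By Fubini's theorem and Bishop--Gromov,
\[
1-\V_X(x,r)\lesssim|1-\V_{X\times\R}((x,t),2r)|+r^2 .
\]
This gives (\ref{main2}) for $n=2$.

Now let $\{y_l\}$ be a maximal $r$-separated subset of $B_1(x_0)$, and let $E_l:=B_r(y_l)\cap B_1(x_0)$. Any choice of one point from each $E_l$ splits into boundedly many $r$-separated sets. Hence
\begin{equation}\label{sup}
\sum_l\sup_{E_l}|1-\V(\cdot,r)|\leqslant Cr^{2-n}.
\end{equation}
Since $\m(E_l)\leqslant Cr^n$, this proves (\ref{main1}). Corollary \ref{mm} follows at once.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sing}]
By Bishop--Gromov, $1-\Theta\leqslant1-\V(\cdot,r)+Cr^2$. Let $N_r(t)$ be the number of sets $E_l$ that meet $S_t$. By (\ref{sup}),
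\[
\int_0^1N_r(t)\,r^{n-2}\dd t\leqslant C .
\]
Since $N_r$ is non-increasing, $N_r(\eps)\leqslant Cr^{2-n}/\eps$. This gives the bound on $\mathscr{H}^n(B_r(S_\eps))$. Moreover $\mathscr{H}^{n-2}(S_t)\leqslant C\liminf_{j\to\infty}N_{1/j}(t)\,j^{2-n}$. Fatou's lemma now gives
\[
\int_{B_1(x_0)}(1-\Theta)\dd\mathscr{H}^{n-2}=\int_0^1\mathscr{H}^{n-2}(S_t)\dd t\leqslant C.\qedhere
\]
\end{proof}

\begin{thebibliography}{BMS23}
\small
\bibitem[ABS19]{ABS19} G. Antonelli, E. Bru\`e, D. Semola, Volume bounds for the quantitative singular strata of non collapsed RCD metric measure spaces, \emph{Anal. Geom. Metr. Spaces} 7 (2019).
\bibitem[AGS14]{AGS14} L. Ambrosio, N. Gigli, G. Savar\'e, Metric measure spaces with Riemannian Ricci curvature bounded from below, \emph{Duke Math. J.} 163 (2014).
\bibitem[AH18]{AH18} L. Ambrosio, S. Honda, Local spectral convergence in $\mathrm{RCD}^*(K,N)$ spaces, \emph{Nonlinear Anal.} 177 (2018).
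\bibitem[AHT18]{AHT18} L. Ambrosio, S. Honda, D. Tewodrose, Short-time behavior of the heat kernel and Weyl's law on $\mathrm{RCD}^*(K,N)$ spaces, \emph{Ann. Global Anal. Geom.} 53 (2018).
\bibitem[BMS23]{BMS23} E. Bru\`e, A. Mondino, D. Semola, The metric measure boundary of spaces with lower Ricci curvature bounds, \emph{Geom. Funct. Anal.} 33 (2023).
\bibitem[BNS22]{BNS22} E. Bru\`e, A. Naber, D. Semola, Boundary regularity and stability for spaces with Ricci bounded below, \emph{Invent. Math.} 228 (2022).
\bibitem[CJN21]{CJN21} J. Cheeger, W. Jiang, A. Naber, Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below, \emph{Ann. of Math.} 193 (2021).
\bibitem[CN15]{CN15} J. Cheeger, A. Naber, Regularity of Einstein manifolds and the codimension 4 conjecture, \emph{Ann. of Math.} 182 (2015).
\bibitem[Col12]{C12} T. H. Colding, New monotonicity formulas for Ricci curvature and applications. I, \emph{Acta Math.} 209 (2012).
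\bibitem[DG16]{DG16} G. De Philippis, N. Gigli, From volume cone to metric cone in the nonsmooth setting, \emph{Geom. Funct. Anal.} 26 (2016).
\bibitem[DG18]{DG18} G. De Philippis, N. Gigli, Non-collapsed spaces with Ricci curvature bounded from below, \emph{J. \'Ec. polytech. Math.} 5 (2018).
\bibitem[Gig15]{G15} N. Gigli, On the differential structure of metric measure spaces and applications, \emph{Mem. Amer. Math. Soc.} 236 (2015).
\bibitem[Gig18]{G18} N. Gigli, Nonsmooth differential geometry, \emph{Mem. Amer. Math. Soc.} 251 (2018).
\bibitem[Han18]{Han18} B.-X. Han, Ricci tensor on $\mathrm{RCD}^*(K,N)$ spaces, \emph{J. Geom. Anal.} 28 (2018).
\bibitem[HP23]{HP23} S. Honda, Y. Peng, A note on the topological stability theorem from RCD spaces to Riemannian manifolds, \emph{Manuscripta Math.} 172 (2023).
\bibitem[Hua26]{Hu26} Z. Huang, Integral type Gauss-Green formula on non-collapsed RCD spaces and its applications, arXiv:2606.01108.
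\bibitem[Jia14]{J14} R. Jiang, Cheeger-harmonic functions in metric measure spaces revisited, \emph{J. Funct. Anal.} 266 (2014).
\bibitem[JL26]{JL26} W. Jiang, G. Liu, An $L^1$ bound for Ricci curvature on K\"ahler manifolds, arXiv:2610.28142.
\bibitem[JLZ16]{JLZ16} R. Jiang, H. Li, H. Zhang, Heat kernel bounds on metric measure spaces and some applications, \emph{Potential Anal.} 44 (2016).
\bibitem[JN21]{JN21} W. Jiang, A. Naber, $L^2$ curvature bounds on manifolds with bounded Ricci curvature, \emph{Ann. of Math.} 193 (2021).
\bibitem[KLP21]{KLP21} V. Kapovitch, A. Lytchak, A. Petrunin, Metric-measure boundary and geodesic flow on Alexandrov spaces, \emph{J. Eur. Math. Soc.} 23 (2021).
\bibitem[LN20]{LN20} N. Li, A. Naber, Quantitative estimates on the singular sets of Alexandrov spaces, \emph{Peking Math. J.} 3 (2020).
\bibitem[LV09]{LV09} J. Lott, C. Villani, Ricci curvature for metric-measure spaces via optimal transport, \emph{Ann. of Math.} 169 (2009).
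\bibitem[Nab20]{N20} A. Naber, Conjectures and open questions on the structure and regularity of spaces with lower Ricci curvature bounds, \emph{SIGMA} 16 (2020), 104.
\bibitem[Ni04]{Ni04} L. Ni, The entropy formula for linear heat equation, \emph{J. Geom. Anal.} 14 (2004).
\bibitem[NV17]{NV17} A. Naber, D. Valtorta, Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps, \emph{Ann. of Math.} 185 (2017).
\bibitem[Pet09]{P09} A. Petrunin, An upper bound for the curvature integral, \emph{St. Petersburg Math. J.} 20 (2009).
\bibitem[Sav14]{S14} G. Savar\'e, Self-improvement of the Bakry--\'Emery condition and Wasserstein contraction of the heat flow in $\mathrm{RCD}(K,\infty)$ metric measure spaces, \emph{Discrete Contin. Dyn. Syst.} 34 (2014).
\bibitem[Ste22]{St22} D. Stern, Scalar curvature and harmonic maps to $S^1$, \emph{J. Differential Geom.} 122 (2022).
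\bibitem[Stu06]{St06} K.-T. Sturm, On the geometry of metric measure spaces. I, II, \emph{Acta Math.} 196 (2006).
\bibitem[Xu26]{X26} G. Xu, Integral of scalar curvature under volume collapse, arXiv:2609.10160.
\end{thebibliography}

\end{document}
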